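\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[a4paper,centering]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\m}{\mathbf{m}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator*{\esssup}{ess\,sup}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Well-posedness of the Vaigant--Kazhikhov system]{Well-posedness of the 2D Vaigant--Kazhikhov system with bounded initial density}
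\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the compressible Navier--Stokes equations on the two-dimensional torus with constant shear viscosity, bulk viscosity $\rho^\beta$ and pressure $\rho^\gamma$. Let $\beta>4/3$ and $\gamma>1$. For every bounded nonnegative initial density and every initial velocity in $H^1$, we prove that there is exactly one global finite energy weak solution. The data may be large, discontinuous and contain vacuum, and competing solutions are not assumed to have bounded density. The solution is advected by a log-Lipschitz flow and depends continuously on the data.
\end{abstract}

\maketitle

\section{Introduction}

Global finite energy weak solutions of the barotropic compressible Navier--Stokes equations were constructed in \cite{Lio98,FNP01}. The classical weak-strong uniqueness theorems \cite{Ger11,FJN12} identify them with a more regular solution, provided the density of the latter has a gradient. This excludes the solutions of Hoff \cite{Hof95} and Desjardins \cite{Des97}, whose density is only bounded. Their uniqueness was proved under additional structure of the density or for a linear pressure \cite{Hof06,DFP20,DM23}. More recently, a uniqueness theorem for two-dimensional flows with bounded density was obtained in \cite{PV26}.

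For constant viscosities, solutions with bounded density are known to be global when the data are small or the bulk viscosity is large. Vaigant and Kazhikhov \cite{VK95} discovered that no such restriction is needed in two dimensions if the bulk viscosity grows with the density. Their model is
\begin{equation}\label{eq:VK}
\begin{cases}
\partial_t\rho+\dv(\rho u)=0,\\
\partial_t(\rho u)+\dv(\rho u\otimes u)+\nabla\rho^\gamma
=\mu\Delta u+\nabla\big((\mu+\rho^\beta)\dv u\big),\\
\rho(0)=\rho_0,\qquad (\rho u)(0)=\rho_0u_0,
\end{cases}
\end{equation}
where $x\in\T^2=\R^2/\mathbb Z^2$, $\mu>0$ and $\beta,\gamma>1$. They treated $\beta>3$ (see also \cite{Per06}), and Huang and Li \cite{HL16} reached $\beta>4/3$ with vacuum. Strong solutions for weaker growth of the bulk viscosity are studied in \cite{FHL26,FJLL26}.

For $\rho_0\in W^{1,q}$, $q>2$, the result of \cite{HL16} is a unique strong solution. For $\rho_0\in L^\infty$ it is the existence of at least one weak solution, and to our knowledge uniqueness has remained open since \cite{VK95}. The closest results we know for a variable viscosity are two. Zodji \cite{Zod23} treats small data whose density is piecewise H\"older across a regular curve. Li, Lu and Shang \cite{LLS26}, who also include a magnetic field, prove weak-strong uniqueness with respect to $H^2$ solutions with positive density.

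In this work we prove uniqueness for all data
\begin{equation}\label{eq:data}
0\le\rho_0\in L^\infty(\T^2),\qquad M:=\int\rho_0\,dx>0,\qquad u_0\in H^1(\T^2),
\end{equation}
and we do so in the whole class of finite energy weak solutions. The strategy comes from the paper of Roveri and Triggiano \cite{RT24} on the rough Euler equation, which builds on Dobrushin \cite{Dob79}. There, an arbitrary weak solution is shown to be Lagrangian by testing it against observables transported by the flow. Two solutions are then compared through an Osgood inequality for the mean distance between their trajectories, which only requires a log-Lipschitz velocity.

Two difficulties are specific to \eqref{eq:VK}. First, the viscous stresses of two solutions $(\rho,u)$ and $(\bar\rho,\bar u)$ differ by a term containing $(\rho^\beta-\bar\rho^\beta)\dv\bar u$. Closeness of trajectories controls the first factor linearly only in a negative Sobolev norm, and the second factor is discontinuous. We therefore regard the discontinuous part of $\dv\bar u$ as an observable, move it onto the trajectories of $u$, and compare $u$ with the velocity that has this new divergence. Second, $\rho$ may be unbounded. We discard a trajectory as soon as the two densities along it differ by a fixed factor, and we show that the discarded mass is quadratically small.

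Several other tools are borrowed. The relative energy inequality is that of \cite{FJN12}, and a potential of order $\rho^\beta$ was added to it in \cite{LLS26}. Correcting a velocity by a gradient in order to remove the pressure goes back to \cite{Hof95,Has11}. Maximal functions are used along trajectories as in \cite{CDL08}.

The notions of solution and the main theorem are stated below. Section~\ref{sec:prelim} collects preliminary facts, and Section~\ref{sec:exist} constructs a reference solution. Section~\ref{sec:flows} couples its flow with the trajectories of an arbitrary weak solution. Section~\ref{sec:uniq} proves uniqueness and continuity with respect to the data.

\subsection{Main results}

Set $\nu(\xi)=2\mu+\xi^\beta$ and $P(\xi)=\xi^\gamma$. In terms of the effective viscous flux and the vorticity,
\[
F=\nu(\rho)\dv u-P(\rho),\qquad \omega=\curl u=\partial_1u_2-\partial_2u_1,
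\]
the momentum equation reads
\begin{equation}\label{eq:mom}
\partial_t(\rho u)+\dv(\rho u\otimes u)=\nabla F+\mu\nabla^\perp\omega,
\qquad \nabla^\perp=(-\partial_2,\partial_1).
\end{equation}
We write $L^a_tX$ for $L^a(0,T;X)$, and we put $\Pi(\xi)=\xi^\gamma/(\gamma-1)$.

\begin{definition}\label{def:weak}
A pair $(\rho,u)$ is a \emph{finite energy solution} of \eqref{eq:VK} on $[0,T]$ if the following hold.
\begin{enumerate}
\item $0\le\rho\in L^\infty_t(L^\beta\cap L^\gamma)$, $u\in L^2_tH^1$, $\sqrt\rho\,u\in L^\infty_tL^2$ and $\sqrt{\nu(\rho)}\dv u\in L^2_tL^2$.
\item The system \eqref{eq:VK}, with its initial conditions, holds in the sense of distributions. So does
\begin{equation}\label{eq:renorm}
\partial_tb(\rho)+\dv(b(\rho)u)=\big(b(\rho)-\rho b'(\rho)\big)\dv u,
\end{equation}
with datum $b(\rho_0)$, whenever $b\in C^1([0,\infty))$ and $b'$ has compact support.
\item For a.e.\ $t\in(0,T)$,
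\[
\int\Big(\frac{\rho|u|^2}{2}+\Pi(\rho)\Big)(t)
+\int_0^t\!\!\int\big(\nu(\rho)|\dv u|^2+\mu\omega^2\big)
\le\int\Big(\frac{\rho_0|u_0|^2}{2}+\Pi(\rho_0)\Big).
\]
\end{enumerate}
\end{definition}

\begin{remark}
This is the usual class of renormalized solutions with bounded energy. The condition $\rho\in L^\infty_tL^\beta$ makes the viscous stress integrable. It already follows from \eqref{eq:renorm}, applied to truncations of $\xi^\beta$, and from the finite dissipation.
\end{remark}

\begin{definition}\label{def:hoff}
A finite energy solution is a \emph{Hoff solution} if $\rho$ is bounded and, with $W=\partial_tu+u\cdot\nabla u$,
\[
u\in L^\infty_tH^1,\qquad (F,\omega)\in L^2_tH^1,\qquad
\sqrt t\,(F,\omega)\in L^\infty_tH^1,\qquad \sqrt t\,W\in L^2_tH^1 .
\]
\end{definition}

No continuity of the density and no Lipschitz bound on the velocity are required. Our result is the following.

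\begin{theorem}\label{thm:main}
Let $\beta,\gamma>1$, let $T>0$, and let $(\rho_0,u_0)$ satisfy \eqref{eq:data}.
\begin{enumerate}
\item (Theorem~\ref{thm:uniq}) If there is a Hoff solution on $[0,T]$, then every finite energy solution with the same data coincides with it.
\item (Theorems~\ref{thm:exist}, \ref{thm:uniq} and \ref{thm:cont}) If $\beta>4/3$, then \eqref{eq:VK} has exactly one finite energy solution on $[0,T]$. It is a Hoff solution, its velocity has a unique flow $\phi_t$, and
\[
\rho(t)=(\phi_t)_\#\rho_0 .
\]
The solution depends continuously on the data, in the sense of Theorem~\ref{thm:cont}.
\end{enumerate}
\end{theorem}

\begin{remark}
The condition $\beta>4/3$ enters only through the result on smooth solutions quoted as Theorem~\ref{thm:HL}. Part (2) extends to every $\beta>1$ for which that statement holds. We do not treat boundaries or a variable shear viscosity.
\end{remark}

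\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and basic inequalities}

The norm of $L^q(\T^2)$ is $\|\cdot\|_q$. Constants hidden in $\lesssim$ never depend on $t\in(0,T)$. They may depend on $T,\mu,\beta,\gamma$, on Lebesgue exponents and, unless otherwise stated, on the solutions under consideration. The operator $\Delta^{-1}$ acts on the zero-mean part of a function, and $\Q=\nabla\Delta^{-1}\dv$. We freely use the boundedness of $\Q$ and $\nabla^2\Delta^{-1}$ on $L^q$ for $1<q<\infty$, and the embeddings $H^1\subset L^q$ for $q<\infty$.

If $0\le\sigma\in L^2$ has integral $M$, the Poincar\'e inequality gives
\begin{equation}\label{eq:poinc}
\|f\|_{H^1}\le C(M,\|\sigma\|_2)\Big(\|\nabla f\|_2+\Big|\int\sigma f\Big|\Big).
\end{equation}
Let $\mathcal M$ be the Hardy--Littlewood maximal operator. For a periodic $f\in W^{1,1}_{\rm loc}$ and $x,y$ outside a null set, one has (see \cite{CDL08})
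\begin{equation}\label{eq:max}
|f(x)-f(y)|\lesssim|x-y|\big(\mathcal M|\nabla f|(x)+\mathcal M|\nabla f|(y)\big).
\end{equation}

The modulus $\ell(\xi)=\xi\log(e+1/\xi)$ is increasing, and $\ell(\xi)\ge\xi$. For $\xi\ge0$ and $\eta,t>0$ it satisfies
\begin{equation}\label{eq:ell}
\ell(\xi)\le\ell(\eta)+\xi\log(e+1/\eta),\qquad
\ell(\sqrt t\,\xi)\lesssim\sqrt t\,\log(e+1/t)\,\ell(\xi).
\end{equation}
The Biot--Savart estimate for a periodic vector field $v$ is
\begin{equation}\label{eq:LL}
|v(x)-v(y)|\lesssim\big(\|\dv v\|_\infty+\|\curl v\|_\infty\big)\,\ell(|x-y|).
\end{equation}
We use Osgood's lemma \cite[Lemma 3.4]{BCD11} in the following form. If $y\ge0$ is bounded, $0\le\kappa\in L^1(0,T)$ and $y(t)\le\int_0^t\kappa\,\ell(y)$ for all $t$, then $y=0$.

Finally, the divergence is recovered from the flux by $\dv u=H(\rho,F)$, where
\begin{equation}\label{eq:H}
H(\xi,f)=\frac{f+\xi^\gamma}{\nu(\xi)}=\frac f{2\mu}+\xi E(\xi,f),\qquad
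E(\xi,f)=\frac{\xi^{\gamma-1}-\xi^{\beta-1}f/(2\mu)}{\nu(\xi)} .
\end{equation}
Since $\beta,\gamma>1$, for $0<\xi,\xi'\le K$ both $J=H$ and $J=E$ satisfy
\begin{equation}\label{eq:Hlip}
\begin{gathered}
|J(\xi,f)|\le C_K(1+|f|),\\
|J(\xi,f)-J(\xi',f')|\le C_K\big((1+|f'|)\,|\log(\xi/\xi')|+|f-f'|\big).
\end{gathered}
\end{equation}

\subsection{Finite energy solutions}

Let $(\rho,u)$ be a finite energy solution. We use the weakly continuous representatives of $\rho$ and $\rho u$, and we write $D_u=\partial_t+u\cdot\nabla$.

Fix a smooth concave $\vartheta$ with $\vartheta(\xi)=\xi$ on $[0,1]$ and $\vartheta=2$ on $[3,\infty)$. The truncations $\vartheta_n(\xi)=n\vartheta(\xi/n)$ satisfy $\xi\vartheta_n'\le\vartheta_n\le\xi$ and increase to $\xi$. Suppose $b\in C^1([0,\infty))$ and $|b|+|\xi b'|\lesssim1+\xi^\beta$. Apply \eqref{eq:renorm} to $b\circ\vartheta_n$. Since $\nu(\rho)\dv u$ is integrable, dominated convergence gives
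\begin{equation}\label{eq:renint}
\int b(\rho(t))=\int b(\rho_0)-\int_0^t\!\!\int\big(\rho b'(\rho)-b(\rho)\big)\dv u
\qquad\text{for a.e.\ }t .
\end{equation}

Call a vector field $\varphi$ \emph{admissible} on $I=[t_0,T]$ if, for all $q<\infty$,
\[
\varphi\in L^\infty(I;W^{1,q}),\qquad \partial_t\varphi\in L^2(I;L^q),\qquad \dv\varphi\in L^2(I;L^\infty).
\]
For some $q>1$ we have $\rho u\in L^\infty_tL^q$ and $\rho u\otimes u\in L^1_tL^q$. Also $F\in L^2_tL^1$. Mollifying an admissible field in space, we therefore obtain
\begin{align}
\Big[\int\rho u\cdot\varphi\Big]_{t_0}^t
&=\int_{t_0}^t\!\!\int\big(\rho u\cdot D_u\varphi-F\dv\varphi-\mu\,\omega\curl\varphi\big),\label{eq:test1}\\
\Big[\int\frac{\rho|\varphi|^2}2\Big]_{t_0}^t
&=\int_{t_0}^t\!\!\int\rho\,\varphi\cdot D_u\varphi .\label{eq:test2}
\end{align}

The growth of the bulk viscosity improves the integrability of the density. The next lemma is proved in Appendix~\ref{app:int}.

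\begin{lemma}\label{lem:int}
Every finite energy solution with data \eqref{eq:data} satisfies $\rho\in L^\infty_tL^s$ for all $s<2\beta$.
\end{lemma}

From now on we fix $s_0\in(2,2\beta)$, and we define $p\in(6,\infty)$ by
\begin{equation}\label{eq:p}
\frac1{s_0}+\frac3p=\frac12 .
\end{equation}

\subsection{Hoff solutions}

Quantities attached to a Hoff solution $(\bar\rho,\bar u)$ carry a bar. We set $\bar d=\dv\bar u$ and
\begin{gather*}
\Lambda=1+\|\bar F\|_{H^1}+\|\bar\omega\|_{H^1},\qquad
\Gamma=\sqrt t\,\big(1+\|\bar W\|_{H^1}\big),\\
B=1+\|\bar F\|_\infty+\|\bar\omega\|_\infty .
\end{gather*}
By definition, $\Lambda,\Gamma\in L^2(0,T)$ and $\Lambda\lesssim t^{-1/2}$.

\begin{lemma}\label{lem:hoff}
For a.e.\ $t$ and every $q<\infty$,
\begin{gather}
\bar\rho\,\bar W=\nabla\bar F+\mu\nabla^\perp\bar\omega,\label{eq:strong}\\
\|\nabla\bar u\|_q\lesssim\Lambda,\qquad \|\bar d\|_\infty\lesssim B,\qquad
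B+\|\nabla\bar F\|_4\lesssim t^{-1/2}\Gamma .\label{eq:hoffb}
\end{gather}
Moreover, $B\log(e+1/t)\in L^1(0,T)$. In particular, $\bar u$ has a unique flow $\phi_t$.
\end{lemma}

\begin{proof}
The first two bounds in \eqref{eq:hoffb} follow from $\bar d=H(\bar\rho,\bar F)$ and the div-curl estimate. Away from $t=0$ we then have $\bar u\in L^\infty W^{1,q}$ and $\partial_t\bar u\in L^2L^q$. So we may test the continuity equation with $\bar u\cdot\varphi$, for $\varphi$ smooth, and \eqref{eq:mom} becomes \eqref{eq:strong}.

Equation \eqref{eq:strong} is a Helmholtz decomposition. Hence
\[
\|\nabla\bar F\|_4+\|\nabla\bar\omega\|_4\lesssim\|\bar W\|_4\lesssim t^{-1/2}\Gamma .
\]
The inequality $\|f\|_\infty\lesssim\|f\|_2^{1/3}\|f\|_{W^{1,4}}^{2/3}$ gives $B\lesssim(t^{-1/2}\Gamma)^{2/3}\le t^{-1/2}\Gamma$. By H\"older's inequality, $\Gamma^{2/3}t^{-1/3}\log(e+1/t)$ is integrable. The flow exists and is unique by \eqref{eq:LL} and \cite[Theorem 3.7]{BCD11}.
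\end{proof}

\section{Existence of solutions}\label{sec:exist}

Weak solutions with data \eqref{eq:data} were constructed in \cite{HL16}. We need one with the regularity of Definition~\ref{def:hoff}, so we recall the construction. It rests on the following result.

\begin{theorem}[{\cite[Theorem 1.1 and Section 3]{HL16}}]\label{thm:HL}
Let $\beta>4/3$ and $\gamma>1$. For smooth data with $\rho_0>0$, the system \eqref{eq:VK} has a global smooth solution with positive density. On $[0,T]$ it satisfies $\rho\le\rho^*$, where $\rho^*$ depends only on $T,\mu,\beta,\gamma,M$ and on upper bounds for $\|\rho_0\|_\infty$ and $\|u_0\|_{H^1}$.
\end{theorem}

The solutions of \cite{HL16} are stated as strong solutions with $\nabla u\in L^1_tL^\infty$. This bound propagates the positivity and the smoothness of the data in the usual way.

\subsection{A priori estimates}

The next estimates are those of Hoff \cite{Hof95}; see also \cite{HL16}.

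\begin{lemma}\label{lem:apriori}
For the solutions of Theorem~\ref{thm:HL}, the norms in Definition~\ref{def:hoff} are bounded by a constant with the same dependence as $\rho^*$. For each $t_0>0$, the norms of $\partial_tu$, $\partial_tF$ and $\partial_t\omega$ in $L^2(t_0,T;L^2)$ are bounded in the same way, with an additional dependence on $t_0$.
\end{lemma}

\begin{proof}
All constants in this proof have the stated dependence. Put $S_{ij}=F\delta_{ij}+\mu(\partial_ju_i-\partial_iu_j)$, so that $\rho W_i=\partial_jS_{ij}$. Then
\[
\|\nabla u\|_q\lesssim1+\|S\|_q\quad(1<q<\infty),\qquad
\|S\|_{H^1}\lesssim\|S\|_2+\|\sqrt\rho\,W\|_2 .
\]
Since $D_u\rho=-\rho\dv u$, we have
\begin{equation}\label{eq:Fdot}
D_uF=\nu(\rho)\dv W+O(1+|\nabla u|^2),\qquad D_u\omega=\curl W+O(|\nabla u|^2).
\end{equation}
Multiply $\rho W=\dv S$ by $W$ and use \eqref{eq:Fdot}. This gives
\[
\frac12\frac d{dt}\int\Big(\frac{F^2}{\nu(\rho)}+\mu\omega^2\Big)+\int\rho|W|^2
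\lesssim1+\|S\|_3^3\lesssim1+\|S\|_2^2\|S\|_{H^1}.
\]
The last expression, with its constant, is at most $\frac12\int\rho|W|^2+C(1+\|S\|_2^4)$. The energy identity bounds $\|S\|_2^2$ in $L^1(0,T)$. By Gr\"onwall's lemma, $S$ is bounded in $L^\infty_tL^2\cap L^2_tH^1$ and $\sqrt\rho\,W$ is bounded in $L^2_tL^2$. Conservation of momentum and \eqref{eq:poinc} then bound $u$ in $L^\infty_tH^1$.

Next, apply $\partial_t+\dv(u\,\cdot)$ to $\rho W_i=\partial_jS_{ij}$. We get
\[
\rho\,D_uW_i=\partial_j\big(D_uS_{ij}+S_{ij}\dv u\big)-\partial_k(S_{ij}\partial_ju_k).
\]
Multiplying by $W_i$ and using \eqref{eq:Fdot} again,
\[
\frac d{dt}\int\rho|W|^2+\mu\|\nabla W\|_2^2
\lesssim1+\|S\|_4^4\lesssim1+\|S\|_2^2\|S\|_{H^1}^2\lesssim1+\int\rho|W|^2 .
\]
Multiply by $t$ and integrate. Since $\int\rho W=0$, inequality \eqref{eq:poinc} gives the two weighted bounds of Definition~\ref{def:hoff}. The bounds on the time derivatives follow from these and from \eqref{eq:Fdot}.
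\end{proof}

\subsection{Existence}

\begin{theorem}\label{thm:exist}
Let $\beta>4/3$ and $\gamma>1$, and let $(\rho_0,u_0)$ satisfy \eqref{eq:data}. Then there is a Hoff solution on $[0,T]$ for every $T>0$.
\end{theorem}

\begin{proof}
Let $\eta_n$ be a sequence of mollifiers. Take the data
\[
\rho_0^n=(1-\tfrac1n)\,\rho_0*\eta_n+\tfrac Mn,\qquad u_0^n=u_0*\eta_n .
\]
They are smooth, have positive density of mass $M$, and are bounded in $L^\infty\times H^1$. By Lemma~\ref{lem:compact}, a subsequence of the corresponding smooth solutions converges to a Hoff solution with data $(\rho_0,u_0)$.
\end{proof}

\section{Lagrangian flows}\label{sec:flows}

In this section and in Sections~\ref{sec:corr}--\ref{sec:result} we assume only $\beta,\gamma>1$. We fix a finite energy solution $(\rho,u)$ and a Hoff solution $(\bar\rho,\bar u)$ with the same data \eqref{eq:data}.

\subsection{Trajectories of a weak solution}

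Since $\int_0^T\!\int\rho|u|^2<\infty$, the superposition principle applies; see \cite[Theorem 8.2.1]{AGS08}, and embed $\T^2$ in $\R^4$ for the periodic case. It gives a measure $\m$ of mass $M$ on absolutely continuous curves $X:[0,T]\to\R^2$ such that
\[
\dot X_t=u(t,X_t)\quad\text{for $\m$-a.e.\ }X,\qquad
(X_t)_\#\m=\rho(t)\,dx\quad\text{on }\T^2 .
\]
We do not assume that $X$ is determined by $X_0$. The norm of $L^q(\m)$ is denoted by $|\cdot|_q$, and $f(X)$ stands for $f(t,X_t)$.

The same principle applies to $(\bar\rho,\bar u)$. As the integral curves of $\bar u$ are unique, it shows that $\bar\rho(t)=(\phi_t)_\#\rho_0$. Hence the curves $Y_t:=\phi_t(X_0)$ satisfy
\[
\dot Y_t=\bar u(t,Y_t),\qquad Y_0=X_0,\qquad (Y_t)_\#\m=\bar\rho(t)\,dx .
\]

\begin{lemma}\label{lem:chain}
Let $I=[t_0,T]$ and $1/q+1/m=1/2$, with $m<\infty$. Suppose that $f\in L^\infty(I;L^q)$, $\nabla u\in L^2(I;L^m)$, $\psi\in L^2(I;L^2)$ and
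\[
\partial_tf+\dv(fu)=\psi+f\dv u,
\]
with datum $f(t_0)$. Then, for a.e.\ $t\in I$ and $\m$-a.e.\ $X$,
\[
f(t,X_t)=f(t_0,X_{t_0})+\int_{t_0}^t\psi(s,X_s)\,ds .
\]
The same statement holds with $(\bar u,Y)$ in place of $(u,X)$.
\end{lemma}

\begin{proof}
Let $f^\varepsilon$ be a mollification of $f$ in space. By the commutator lemma \cite[Lemma II.1]{DL89}, $D_uf^\varepsilon\to\psi$ in $L^2(I;L^2)$. The chain rule holds for $f^\varepsilon$ along each curve. By Lemma~\ref{lem:int},
\[
|v(X_t)|_1=\int\rho(t)|v|\lesssim\|v\|_2\qquad\text{for all }v\in L^2 .
\]
So we can pass to the limit in $L^1(\m)$. The proof for $Y$ is identical.
\end{proof}

\begin{lemma}\label{lem:dens}
Define
\[
\varrho(t)=\rho_0(X_0)\,e^{-\int_0^t\dv u(s,X_s)\,ds},\qquad
\bar\varrho(t)=\rho_0(X_0)\,e^{-\int_0^t\bar d(s,Y_s)\,ds}.
\]
For $\m$-a.e.\ curve these are positive absolutely continuous functions. For a.e.\ $t$ we have $\varrho(t)=\rho(t,X_t)$ and $\bar\varrho(t)=\bar\rho(t,Y_t)$, $\m$-a.e.
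\end{lemma}

\begin{proof}
We have $\int_0^T|\dv u(X)|_1\,dt<\infty$. Also $0<\rho(t,X_t)<\infty$ $\m$-a.e., because $X_t$ has law $\rho(t)$.

Choose $\zeta_n\in C^1(\R)$ with $\zeta_n'$ compactly supported, $0\le\zeta_n'\le1$, and $\zeta_n(y)=y$ on $[-n,n]$. By \eqref{eq:renorm}, Lemma~\ref{lem:chain} applies to $f=\zeta_n(\log\rho)$, with $q=\infty$ and $\psi=-\zeta_n'(\log\rho)\dv u$. Let $n\to\infty$ and use dominated convergence. The same argument applies to $\bar\rho$.
\end{proof}

\subsection{Distance between the two flows}

We compare the two densities along each pair of curves. Set
\[
r=\log(\varrho/\bar\varrho),\qquad r^*(t)=\max_{s\le t}|r(s)|,\qquad
\tau=\inf\{t:\ r^*(t)\ge2\},
\]
with $\inf\emptyset=\infty$, and let
\[
\chi=\min\{1,(2-r^*)_+\},\qquad K=e^2\|\bar\rho\|_{L^\infty_{t,x}} .
\]
Then $\varrho\le K$ for $t<\tau$, and $\chi=0$ for $t\ge\tau$. Moreover, $\chi$ is absolutely continuous, with $|\dot\chi|\le|\dot r|\one_{t<\tau}$.

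For a function $c$ on the space of curves, let $[c]_X$ and $[c]_Y$ be the densities of $(X_t)_\#(c\,\m)$ and $(Y_t)_\#(c\,\m)$. For $1\le q\le\infty$,
\begin{equation}\label{eq:push}
\begin{gathered}
|f(X)\one_{\varrho\le K}|_q+|f(Y)|_q\lesssim\|f\|_q,\\
\|[c\one_{\varrho\le K}]_X\|_q+\|[c]_Y\|_q\lesssim|c|_q .
\end{gathered}
\end{equation}
The first line holds because the relevant laws have bounded densities. The second follows by duality.

We measure the distance between the solutions by three quantities:
\[
D(t)=\big|(X_t-Y_t)\one_{t<\tau}\big|_p,\qquad
R(t)=\big|\min\{r^*(t),2\}\big|_2,\qquad
h(t)^2=\int_{\{\rho(t)>K\}}\nu(\rho).
\]
Note that
\begin{equation}\label{eq:killed}
|1-\chi|_2\le R,\qquad \int_{\{\rho>K\}}\rho\le\m(\tau\le t)\le R^2 .
\end{equation}
By \eqref{eq:max}, \eqref{eq:push} and the maximal inequality, if $1<q<\infty$ and $1\ge1/m\ge1/p+1/q$, then
\begin{equation}\label{eq:transfer}
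\big|(f(X)-f(Y))\one_{t<\tau}\big|_m\lesssim D\,\|\nabla f\|_q .
\end{equation}
Finally, we put
\[
G(t)=\esssup_{s\le t}\,(D+R+h)(s),\qquad Z(t)=\sup_{0<s\le t}s^{-1/2}G(s).
\]

\begin{lemma}\label{lem:G}
Let $j=\|\one_{\rho>K}\sqrt{\nu(\rho)}\dv u\|_2$. Then
\begin{equation}\label{eq:G}
G(t)\lesssim\int_0^t\Big(\big|(\dot X-\dot Y)\one_{s<\tau}\big|_p+\big|\dot r\,\one_{s<\tau}\big|_2+j\Big)\,ds .
\end{equation}
In particular, $Z$ is bounded and $Z(t)\to0$ as $t\to0$.
\end{lemma}

\begin{proof}
By Minkowski's inequality, the first two terms on the right bound $D$ and $R$.

For $h$, take $0\le\Theta\in C^1$ with $\Theta=0$ on $[0,K]$ and $\Theta(\xi)=\xi^\beta$ on $[2K,\infty)$. Then $\Theta(\rho_0)=0$ and $|\xi\Theta'-\Theta|\lesssim\nu(\xi)\one_{\xi>K}$. By \eqref{eq:killed} and \eqref{eq:renint},
\[
h(t)^2\lesssim R(t)^2+\int\Theta(\rho(t))\lesssim R(t)^2+G(t)\int_0^tj\,ds .
\]
Since $h$ is bounded, Young's inequality gives \eqref{eq:G}.

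By \eqref{eq:push}, the integrand in \eqref{eq:G} is at most a constant times
\[
\|u\|_{H^1}+\|\bar u\|_{H^1}+\|\sqrt{\nu(\rho)}\dv u\|_2 ,
\]
which belongs to $L^2(0,T)$. Hence $G(t)=o(\sqrt t)$.
\end{proof}

Combining \eqref{eq:Hlip}, \eqref{eq:transfer} and \eqref{eq:hoffb}, we find that for $J=H$ and $J=E$,
\begin{equation}\label{eq:Jdiff}
\Big|\big(J(\varrho,\bar F(X))-J(\bar\varrho,\bar F(Y))\big)\one_{t<\tau}\Big|_2
\lesssim BR+D\|\nabla\bar F\|_4\lesssim\Gamma Z .
\end{equation}

\section{Uniqueness of the solution}\label{sec:uniq}

\subsection{The corrected velocity}\label{sec:corr}

By \eqref{eq:H}, the divergence of $\bar u$ splits into a continuous part and a part carried by the mass:
\begin{equation}\label{eq:g}
\bar d=\frac{\bar F}{2\mu}+[g]_Y,\qquad
g:=E(\bar\varrho,\bar F(Y))=\frac{\bar\varrho^{\,\gamma-1}-\bar\varrho^{\,\beta-1}\bar d(Y)}{2\mu}.
\end{equation}
We move the second part from $Y$ to $X$ along the curves that have not been discarded. Define
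\[
a=\chi g,\qquad k=[a]_X,\qquad \bar k=[a]_Y,\qquad
\Phi=\nabla\Delta^{-1}(k-\bar k),
\]
and
\[
U=\bar u+\Phi,\qquad z=u-U .
\]
The function $k-\bar k$ has zero mean. Therefore
\begin{equation}\label{eq:divU}
\curl U=\bar\omega,\qquad
\dv U=\bar d+k-\bar k=\frac{\bar F}{2\mu}+[\chi g]_X+[(1-\chi)g]_Y .
\end{equation}

We also split the pressure and its potential. Put
\[
P_1(\xi)=\min\{\xi,K\}^\gamma,\qquad P_2=P-P_1,\qquad
\Pi_i(\xi)=\xi\int_0^\xi\frac{P_i(\zeta)}{\zeta^2}\,d\zeta .
\]
Then $\Pi=\Pi_1+\Pi_2$ and $\xi\Pi_i'-\Pi_i=P_i$. The function $\Pi_1$ grows linearly, $\Pi_2$ vanishes on $[0,K]$, and
\begin{equation}\label{eq:P2}
0\le P_2(\xi)\lesssim\Pi_2(\xi)+\one_{\xi>K}.
\end{equation}
The relative energy and its dissipation are
\[
\cE=\int\Big(\frac{\rho|z|^2}2+\Pi_2(\rho)\Big),\qquad
\cD^2=\int\big(\nu(\rho)|\dv z|^2+\mu|\curl z|^2\big).
\]
By \eqref{eq:poinc} and Lemma~\ref{lem:int},
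\begin{equation}\label{eq:zH1}
\|z\|_{H^1}\lesssim\cD+\cE^{1/2}.
\end{equation}

The reason for introducing $U$ is the last estimate of the next lemma. It says that the flux of $U$, computed with the density of the weak solution, is close to $\bar F$.

\begin{lemma}\label{lem:U}
For a.e.\ $t$ and every $q<\infty$,
\begin{gather}
\|k\|_q+\|\nabla U\|_q\lesssim\Lambda,\qquad \|\dv U\|_\infty\lesssim B,\label{eq:U1}\\
\|\Phi\|_p\lesssim BD,\qquad \|\Phi\|_5\lesssim Z .\label{eq:U2}
\end{gather}
Moreover, the defect $Q:=\nu(\rho)\dv U-P_1(\rho)-\bar F$ satisfies
\begin{equation}\label{eq:Q}
\|\nu(\rho)^{-1/2}Q\|_2\lesssim\Gamma Z .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:Hlip} we have $|g|_q\lesssim\Lambda$ and $|g|_\infty\lesssim B$. Hence \eqref{eq:U1} follows from \eqref{eq:push} and \eqref{eq:hoffb}.

Given a vector field $f$, let $\varphi=\Delta^{-1}\dv f$. Then
\begin{equation}\label{eq:dual}
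\int\Phi\cdot f\,dx=-\int a\,\big(\varphi(X)-\varphi(Y)\big)\,d\m .
\end{equation}
Apply \eqref{eq:transfer}. Taking $f\in L^{p'}$ and using $|a|_\infty\lesssim B$, we get the first bound in \eqref{eq:U2}. Since $1/p+4/5<1$, we may also take $f\in L^{5/4}$ and use a finite Lebesgue norm of $a$. This gives $\|\Phi\|_5\lesssim\Lambda D\lesssim Z$.

We turn to \eqref{eq:Q}. On $\{\rho>K\}$ we have $|Q|\lesssim\nu(\rho)B$, so this set contributes at most $CBh\lesssim\Gamma Z$.

On $\{\rho\le K\}$, the function $\nu(\rho)$ is bounded and $Q/\nu(\rho)=\dv U-H(\rho,\bar F)$. Let $g'=E(\varrho,\bar F(X))\one_{\varrho\le K}$, so that $H(\rho,\bar F)=\bar F/(2\mu)+[g']_X$ on this set. By \eqref{eq:divU},
\[
\frac Q{\nu(\rho)}=[\chi(g-g')]_X-[(1-\chi)g']_X+[(1-\chi)g]_Y .
\]
We estimate each term in $L^2$ with \eqref{eq:push}. The first is at most $C\Gamma Z$ by \eqref{eq:Jdiff}. The other two are at most $CBR\lesssim\Gamma Z$ by \eqref{eq:killed}.
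\end{proof}

Next we compute the acceleration of $U$ along the weak solution.

\begin{lemma}\label{lem:acc}
The field $U$ is admissible on $[t_0,T]$ for every $t_0>0$. For a.e.\ $t$,
\begin{multline}\label{eq:acc}
\Big|\int\rho z\cdot(D_uU-\bar W)\Big|
\lesssim\Lambda\,\cE^{1/2}\big(\|z\|_{H^1}+Z\big)\\
+\big(\Gamma+\Lambda+\|u\|_{H^1}\big)Z\,\|z\|_{H^1}.
\end{multline}
\end{lemma}

\begin{proof}
\emph{Step 1: the time derivative of the observable.} Taking the divergence of the identity that defines $\bar W$ gives
\[
\partial_t\bar d+\dv(\bar d\,\bar u)=\big(\dv\bar W-\partial_i\bar u_j\partial_j\bar u_i\big)+\bar d^{\,2}.
\]
On $[t_0,T]$, Lemma~\ref{lem:chain} applies with $q=m=4$. So $\bar d(Y)$ has an absolutely continuous version, whose derivative is the term in parentheses evaluated along $Y$. By \eqref{eq:g} and Lemma~\ref{lem:dens}, $g$ is absolutely continuous too, and
\[
|\dot g|_2\lesssim\|\bar W\|_{H^1}+\Lambda^2 .
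\]
Furthermore, $|\dot\chi|_2\le|\dot r\one_{t<\tau}|_2\lesssim\|u\|_{H^1}+\Lambda$. Since $\dot a=\dot\chi g+\chi\dot g$ and $\Lambda\lesssim t^{-1/2}$, we obtain
\begin{equation}\label{eq:adot}
|\dot a|_q\lesssim t^{-1/2}\big(\Gamma+\Lambda+\|u\|_{H^1}\big)\qquad\text{for every }q<2 .
\end{equation}
Both $a$ and $\dot a$ vanish for $t>\tau$.

\emph{Step 2: the equation for $\Phi$.} Differentiate $\int a\,\varphi(X)\,d\m$ and $\int a\,\varphi(Y)\,d\m$ in time, for smooth $\varphi$. This gives
\[
\partial_tk+\dv(ku)=[\dot a]_X,\qquad \partial_t\bar k+\dv(\bar k\bar u)=[\dot a]_Y .
\]
Write $w=u-\bar u=z+\Phi$. Then $ku-\bar k\bar u=kw+\bar u\dv\Phi$, and hence
\[
\partial_t\Phi=-\Q(kw)-\Q(\bar u\dv\Phi)+\Xi,\qquad
\Xi:=\nabla\Delta^{-1}\big([\dot a]_X-[\dot a]_Y\big).
\]
By \eqref{eq:U1}, \eqref{eq:adot} and the Sobolev embedding, $\partial_t\Phi\in L^2(t_0,T;L^q)$ for all $q<\infty$. Together with \eqref{eq:U1} and Lemma~\ref{lem:hoff}, this shows that $U$ is admissible. We also obtain
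\begin{equation}\label{eq:DuU}
D_uU-\bar W=w\cdot\nabla U-\Q(kw)+\mathcal C+\Xi,
\end{equation}
where $\mathcal C:=\bar u\cdot\nabla\Phi-\Q(\bar u\dv\Phi)$.

\emph{Step 3: the commutator.} We use the identities
\begin{gather*}
\dv(\bar u\dv\Phi)=\dv\big(\bar u\cdot\nabla\Phi+\bar d\,\Phi-\Phi\cdot\nabla\bar u\big),\\
\bar u\cdot\nabla\Phi=\nabla(\bar u\cdot\Phi)-\Phi_j\nabla\bar u_j .
\end{gather*}
The second one holds because $\Phi$ is a gradient. Since $I-\Q$ annihilates gradients,
\[
\mathcal C=-(I-\Q)(\Phi_j\nabla\bar u_j)-\Q\big(\bar d\,\Phi-\Phi\cdot\nabla\bar u\big).
\]
No derivative of $\Phi$ remains. By \eqref{eq:U1} with $q=20$ and by \eqref{eq:U2},
\[
\|w\cdot\nabla U-\Q(kw)+\mathcal C\|_4
\lesssim\Lambda\big(\|z\|_5+\|\Phi\|_5\big)\lesssim\Lambda\big(\|z\|_{H^1}+Z\big).
\]
Also $\|\rho z\|_{4/3}\le\|\rho\|_2^{1/2}\|\sqrt\rho\,z\|_2\lesssim\cE^{1/2}$. This accounts for the first term on the right of \eqref{eq:acc}.

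\emph{Step 4: the term $\Xi$.} Let $1/q=1/s_0+1/p$ and $\varphi=\Delta^{-1}\dv(\rho z)$. By Lemma~\ref{lem:int},
\[
\|\nabla\varphi\|_q\lesssim\|\rho\|_{s_0}\|z\|_p\lesssim\|z\|_{H^1}.
\]
As in \eqref{eq:dual},
\[
\int\rho z\cdot\Xi\,dx=-\int\dot a\,\big(\varphi(X)-\varphi(Y)\big)\,d\m .
\]
Let $1/q_1=1/2+1/p$. Then $q_1<2$, and $1/q_1+1/p+1/q=1$ by \eqref{eq:p}. By \eqref{eq:transfer}, the last integral is at most $C|\dot a|_{q_1}D\,\|z\|_{H^1}$ in absolute value. Now use \eqref{eq:adot} and $D\le\sqrt t\,Z$.
\end{proof}

\subsection{Relative energy estimate}

Set
\[
\kappa=\Gamma^2+\Lambda^2+\|u\|_{H^1}^2+B\log(e+1/t)\in L^1(0,T).
\]
The function $\cE$ is bounded, because $\rho\in L^\infty_tL^2$ and $U\in L^\infty_tL^4$ by \eqref{eq:U2}. Also $\cD\in L^2(t_0,T)$ for every $t_0>0$, by \eqref{eq:U1}.

\begin{proposition}\label{prop:energy}
For a.e.\ $t\in(0,T)$,
\begin{equation}\label{eq:energy}
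\cE(t)+\int_0^t\cD^2\,ds\lesssim\int_0^t\kappa\,(\cE+Z^2)\,ds .
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: the inequality.} Put $F_1=\nu(\rho)\dv u-P_1(\rho)$. Subtract \eqref{eq:renint}, with $b=\Pi_1$, from the energy inequality. Since $\Pi_2(\rho_0)=0$, we get
\[
\int\Big(\frac{\rho|u|^2}2+\Pi_2(\rho)\Big)(t)
+\int_0^t\!\!\int\big(F_1\dv u+\mu\omega^2\big)\le\int\frac{\rho_0|u_0|^2}2 .
\]
Now subtract \eqref{eq:test1} and add \eqref{eq:test2}, both with $\varphi=U$ on $[t_0,t]$. As $F=F_1-P_2(\rho)$, the result is
\begin{multline*}
\cE(t)+\int_{t_0}^t\!\!\int\big(F_1\dv z+\mu\,\omega\curl z\big)\\
\le\epsilon(t_0)-\int_{t_0}^t\!\!\int\big(\rho z\cdot D_uU+P_2(\rho)\dv U\big),
\end{multline*}
where
\[
\epsilon(t_0)=\int\frac{\rho_0|u_0|^2}2
+\int\Big(\frac{\rho|U|^2}2-\rho u\cdot U\Big)(t_0)
-\int_0^{t_0}\!\!\int\big(F_1\dv u+\mu\omega^2\big).
\]
We have $F_1=\nu(\rho)\dv z+Q+\bar F$ and $\omega=\curl z+\bar\omega$. By \eqref{eq:strong},
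\[
\int\big(\bar F\dv z+\mu\,\bar\omega\curl z\big)=-\int\bar\rho\,\bar W\cdot z .
\]
Therefore
\begin{equation}\label{eq:rel}
\cE(t)+\int_{t_0}^t\cD^2\,ds\le\epsilon(t_0)+\int_{t_0}^t(I_1+I_2+I_3+I_4)\,ds,
\end{equation}
with
\begin{align*}
I_1&=-\int Q\dv z, & I_2&=-\int P_2(\rho)\dv U,\\
I_3&=\int(\bar\rho-\rho)\,\bar W\cdot z, & I_4&=-\int\rho z\cdot(D_uU-\bar W).
\end{align*}

\emph{Step 2: the four terms.} By \eqref{eq:Q}, $|I_1|\lesssim\Gamma Z\cD$. By \eqref{eq:P2} and \eqref{eq:U1},
\[
|I_2|\lesssim B(\cE+h^2)\lesssim B(\cE+Z^2).
\]
For $I_3$, let $f=\bar W\cdot z$. Then $I_3=\int(f(Y)-f(X))\,d\m$, and
\[
\|\nabla f\|_{4/3}+\|f\|_4\lesssim\|\bar W\|_{H^1}\|z\|_{H^1}.
\]
By \eqref{eq:transfer}, the curves with $\tau>t$ contribute at most $CD\|\nabla f\|_{4/3}$. By \eqref{eq:killed} and $\rho\in L^\infty_tL^2$, the remaining curves contribute at most
\[
R\,\big(|f(X)|_2+|f(Y)|_2\big)\lesssim R\,\|f\|_4 .
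\]
Hence $|I_3|\lesssim\Gamma Z\|z\|_{H^1}$. The term $I_4$ is bounded in \eqref{eq:acc}.

Using \eqref{eq:zH1} and Young's inequality, we conclude that
\begin{equation}\label{eq:Isum}
|I_1|+|I_2|+|I_3|+|I_4|\le\tfrac12\cD^2+C\kappa\,(\cE+Z^2).
\end{equation}

\emph{Step 3: the initial time.} Choose $t_n\to0$, outside a null set of times, such that $\bar u(t_n)$ converges to some $v$ weakly in $H^1$ and strongly in $L^4$. Since $\bar\rho(t_n)\rightharpoonup\rho_0$ and $(\bar\rho\bar u)(t_n)\rightharpoonup\rho_0u_0$, we have $\rho_0v=\rho_0u_0$.

By \eqref{eq:U2} and Lemma~\ref{lem:G}, $\Phi(t_n)\to0$ in $L^4$. So $U(t_n)\to v$ in $L^4$. Moreover, $\rho(t_n)\rightharpoonup\rho_0$ in $L^2$ and $(\rho u)(t_n)\rightharpoonup\rho_0u_0$ in $L^{4/3}$. It follows that
\[
\epsilon(t_n)\to\frac12\int\rho_0|u_0-v|^2=0 .
\]
Insert \eqref{eq:Isum} in \eqref{eq:rel} with $t_0=t_n$, absorb the dissipation, and let $n\to\infty$.
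\end{proof}

\subsection{Uniqueness result}\label{sec:result}

It remains to control the distance between the flows by the relative energy. Let
\[
N(t)^2=\esssup_{s\le t}\cE(s)+\int_0^t\cD^2\,ds,
\]
which is finite by Proposition~\ref{prop:energy}.

\begin{proposition}\label{prop:Z}
For all $t\in(0,T]$,
\begin{equation}\label{eq:Z}
Z(t)\lesssim N(t)+\Big(\int_0^t\kappa Z^2\,ds\Big)^{1/2}+\int_0^t\kappa\,\ell(Z)\,ds .
\end{equation}
\end{proposition}

\begin{proof}
We estimate the three terms in \eqref{eq:G}. First,
\[
\dot X-\dot Y=z(X)+\Phi(X)+\bar u(X)-\bar u(Y).
\]
Use \eqref{eq:push}, \eqref{eq:U2}, \eqref{eq:LL} and the first inequality in \eqref{eq:ell}. They give
\[
\big|(\dot X-\dot Y)\one_{t<\tau}\big|_p\lesssim\|z\|_{H^1}+B\,\ell(D).
\]

Second, for $t<\tau$ we have $\varrho\le K$, and therefore
\begin{align*}
-\dot r&=\dv u(X)-\bar d(Y)\\
&=\dv z(X)+\frac Q{\nu(\rho)}(X)+H(\varrho,\bar F(X))-H(\bar\varrho,\bar F(Y)).
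\end{align*}
By \eqref{eq:push}, \eqref{eq:Q} and \eqref{eq:Jdiff}, it follows that $|\dot r\one_{t<\tau}|_2\lesssim\cD+\Gamma Z$.

Third, $\dv u=\dv z+\dv U$ and \eqref{eq:U1} give $j\lesssim\cD+Bh\lesssim\cD+\Gamma Z$.

Adding these bounds and using \eqref{eq:zH1},
\[
G(t)\lesssim\int_0^t\Big(\cD+\cE^{1/2}+\Gamma Z+B\,\ell\big(\sqrt s\,Z\big)\Big)\,ds .
\]
Apply the Cauchy--Schwarz inequality to the first three terms, and the second inequality in \eqref{eq:ell} to the last one. This bounds $t^{-1/2}G(t)$ by the right-hand side of \eqref{eq:Z}, which is nondecreasing in $t$.
\end{proof}

\begin{theorem}\label{thm:uniq}
Let $\beta,\gamma>1$. Let $(\rho,u)$ be a finite energy solution and $(\bar\rho,\bar u)$ a Hoff solution on $[0,T]$, with the same data \eqref{eq:data}. Then $(\rho,u)=(\bar\rho,\bar u)$ a.e. In particular, $\rho$ is bounded and $\rho(t)=(\phi_t)_\#\rho_0$.
\end{theorem}

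\begin{proof}
The function $\cZ=N+Z$ is bounded and nondecreasing. By Propositions~\ref{prop:energy} and \ref{prop:Z},
\[
\cZ(t)\lesssim\Big(\int_0^t\kappa\,\cZ^2\Big)^{1/2}+\int_0^t\kappa\,\ell(\cZ)
\le\Big(\cZ(t)\int_0^t\kappa\,\ell(\cZ)\Big)^{1/2}+\int_0^t\kappa\,\ell(\cZ).
\]
Young's inequality gives $\cZ(t)\lesssim\int_0^t\kappa\,\ell(\cZ)$. By Osgood's lemma, $\cZ=0$ on $[0,T]$.

Since $R=0$, almost no curve is discarded. Since $D=0$, we have $X=Y$ $\m$-a.e., and hence $\rho=\bar\rho$. Finally, $\Phi=0$ by \eqref{eq:U2} and $z=0$ by \eqref{eq:zH1}. So $u=\bar u$ a.e., including in the vacuum region.
\end{proof}

\subsection{Continuity of the solution map}

For $\beta>4/3$, Theorems~\ref{thm:exist} and \ref{thm:uniq} assign one finite energy solution to each datum. The following result completes the proof of Theorem~\ref{thm:main}.

\begin{theorem}\label{thm:cont}
Let $\beta>4/3$ and $\gamma>1$. Let $(\rho_0^n,u_0^n)$ be data satisfying \eqref{eq:data}, all of mass $M$ and bounded in $L^\infty\times H^1$. Suppose that they converge to $(\rho_0,u_0)$ in $L^1\times L^2$. Then the corresponding solutions satisfy
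\[
\rho_n\to\rho\quad\text{in }L^q((0,T)\times\T^2)\text{ for all }q<\infty,\qquad
u_n\to u\quad\text{in }L^2_tH^1 .
\]
\end{theorem}

\begin{proof}
Suppose first that the data are smooth with positive density. By Lemma~\ref{lem:compact}, every subsequence has a further subsequence converging to a Hoff solution with data $(\rho_0,u_0)$. By Theorem~\ref{thm:uniq} this limit is $(\rho,u)$, so the whole sequence converges.

In general, apply the first case to the regularizations of $(\rho_0^n,u_0^n)$ used in Theorem~\ref{thm:exist}. For each $n$ we obtain a smooth solution within distance $1/n$ of $(\rho_n,u_n)$ in $L^1_{t,x}\times L^2_tH^1$. We may also require its datum to be within distance $1/n$ of $(\rho_0^n,u_0^n)$ in $L^1\times L^2$. These smooth solutions converge to $(\rho,u)$ by the first case, and so do $(\rho_n,u_n)$. The densities are uniformly bounded, so they converge in every $L^q$ with $q<\infty$.
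\end{proof}

\appendix

\section{A compactness argument}

The strong convergence of the density is obtained by the argument of Lions \cite{Lio98}.

\begin{lemma}\label{lem:compact}
Let $\beta>4/3$ and $\gamma>1$. Let $(\rho_n,u_n)$ be solutions given by Theorem~\ref{thm:HL}, whose data have mass $M$, are bounded in $L^\infty\times H^1$, and converge to $(\rho_0,u_0)$ in $L^1\times L^2$. Then a subsequence converges in $L^q_{t,x}\times L^2_tH^1$, for all $q<\infty$, to a Hoff solution with data $(\rho_0,u_0)$.
\end{lemma}

\begin{proof}
Use Lemma~\ref{lem:apriori}, the Aubin--Lions lemma on each interval $[t_0,T]$, and the uniform bounds in $L^\infty_tL^2$. Along a subsequence, $u_n$, $F_n$ and $\omega_n$ converge strongly in $L^2_tL^2$ to some $u$, $F$ and $\omega$. The estimate on $B$ in Lemma~\ref{lem:hoff} is uniform in $n$, so $F\in L^1_tL^\infty$ by Fatou's lemma.

By the continuity equation we may assume that $\rho_n(t)\rightharpoonup\rho(t)$ in $L^2$ for every $t$. The limit is a bounded solution of the continuity equation with velocity $u\in L^2_tH^1$. It is therefore renormalized and continuous in time with values in $L^2$ \cite{DL89}.

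Let $\eta(\xi)=\xi\log\xi$. The renormalized equations and the weak convergence of $\dv u_n$ give
\[
\int\big(\eta(\rho_n)-\eta(\rho)\big)(t)=-\int_0^t\!\!\int(\rho_n-\rho)\dv u_n+o(1).
\]
Here $\dv u_n=H(\rho_n,F_n)$. Since $F_n\to F$ strongly and $\rho_n\rightharpoonup\rho$, we may replace it by $H(\rho_n,F)-H(\rho,F)$ up to another $o(1)$. This difference is at most $C(1+|F|)|\rho_n-\rho|$ in absolute value.

Set $y(t)=\limsup_n\|\rho_n(t)-\rho(t)\|_2^2$. The function $\eta(\xi)-\xi^2/(2\rho^*)$ is convex on $[0,\rho^*]$. Weak lower semicontinuity and Fatou's lemma thus give
\[
y(t)\le C\int_0^t(1+\|F\|_\infty)\,y\,ds .
\]
Hence $y=0$, and $\rho_n\to\rho$ in $L^q_{t,x}$ for all $q<\infty$.

It follows that $\dv u_n\to H(\rho,F)$ in $L^2_tL^2$. So $u_n\to u$ in $L^2_tH^1$, and $F$ is the effective flux of $(\rho,u)$. We can now pass to the limit in \eqref{eq:VK}. The energy inequality and the bounds of Definition~\ref{def:hoff} follow by lower semicontinuity.
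\end{proof}

\section{Integrability of the density}\label{app:int}

We use the test functions of \cite{Lio98}. As in \cite{VK95}, the bulk viscosity turns the resulting estimate into one that is uniform in time.

\begin{proof}[Proof of Lemma~\ref{lem:int}]
We prove the following claim: if $\rho\in L^\infty_tL^s$ and $0<\theta<\min\{s-1,s/2\}$, then $\rho\in L^\infty_tL^{\beta+\theta}$. Starting from $s=\beta>1$, finitely many applications reach any exponent below $2\beta$.

Let $b_0\in C^1$ be nondecreasing, with $b_0=0$ on $[0,1]$ and $b_0(\xi)=\xi^\theta$ on $[2,\infty)$. Put $b=b_0\circ\vartheta_n$. Then $b+\xi b'\lesssim1+\xi^\theta$ uniformly in $n$. By \eqref{eq:renorm}, the field $\Psi=\nabla\Delta^{-1}b(\rho)$ is admissible on $[0,T]$, and
\[
D_u\Psi=u\cdot\nabla\Psi-\Q(b(\rho)u)+\nabla\Delta^{-1}\big((b(\rho)-\rho b'(\rho))\dv u\big).
\]

Let $m=s/\theta$, so that $m>\max\{2,s'\}$, and fix $m_1\in(s',m)$. The functions $b(\rho)$ and $\rho b'(\rho)$ are bounded in $L^\infty_tL^m$, uniformly in $n$. Hence, again uniformly in $n$,
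\[
\|\Psi\|_\infty\lesssim1,\qquad \|D_u\Psi\|_{m_1}\lesssim\|u\|_{H^1}.
\]
For the last term of $D_u\Psi$ we used $W^{1,q}\subset L^m$, where $1/q=1/2+1/m<1$. Since $m_1>s'$,
\[
\int\rho|u||D_u\Psi|\lesssim\|\rho\|_s\|u\|_{H^1}^2 .
\]

Now apply \eqref{eq:test1} with $\varphi=\Psi$. We have $\curl\Psi=0$ and $\dv\Psi=b(\rho)-\int b(\rho)$. Since $F$ is integrable and $P(\rho)b(\rho)\ge0$, we obtain
\[
-\int_0^t\!\!\int\nu(\rho)\,b(\rho)\dv u\le C
\]
with $C$ independent of $n$ and $t$.

Define $A_n(\xi)=\xi\int_0^\xi\nu(\zeta)b(\zeta)\zeta^{-2}\,d\zeta$. Then $\xi A_n'-A_n=\nu b$. For fixed $n$, both $A_n$ and $\xi A_n'$ are $O(1+\xi^\beta)$. By \eqref{eq:renint},
\[
\int A_n(\rho(t))\le\int A_n(\rho_0)+C\qquad\text{for a.e.\ }t .
\]
The right-hand side is bounded in $n$, because $\rho_0$ is bounded. As $n\to\infty$, $A_n$ increases to a function that is at least $c\,\xi^{\beta+\theta}$ for large $\xi$. Monotone convergence proves the claim.
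\end{proof}

\end{document}
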